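\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\setlist{label={(\roman*)}, wide=0pt, nosep}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\mS{\mathscr S}
\def\ve{\varepsilon}\def\vp{\varphi}\def\ka{\kappa}\def\pa{\partial}
\def\ol{\overline}\def\wt{\widetilde}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\lc{\operatorname{lc}}

\begin{document}

\title[Energy-dependent potentials with bound states]
{Inverse scattering with bound states for energy-dependent potentials and global dynamics of the Kaup--Boussinesq system}
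\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger equations on the line with real, linearly energy-dependent Schwartz potentials, together with their isospectral flow, the Kaup--Boussinesq system. Eigenvalues may be non-real and multiple. We reduce the inverse scattering problem to the case without eigenvalues and show that, along each orbit of the flow, it is solvable at all but a discrete set of times. It follows that every solution of the Kaup--Boussinesq system continues uniquely through blow-up to the whole $(x,t)$-plane minus a discrete set. We classify the singularities: each is asymptotically self-similar, with a profile given by a Wronskian of Hermite polynomials. For positive depth we prove soliton resolution, with explicit phase shifts, for all Schwartz data.
\end{abstract}

\maketitle

\section{Introduction}

Fix $m\ge0$. The subject of this paper is the equation
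\begin{equation}\label{eq}
-y''+(q(x)+2kp(x))y=(k^2-m^2)y,\qquad (x,k)\in\R\times\C,
\end{equation}
with real $p,q$ in the Schwartz class $\mS$. Put $h=m^2+q+p^2$. Then \eqref{eq} is the first equation of the Lax pair
\begin{equation}\label{lax}
y''=Uy,\qquad y_t=(k+p)y'-\tfrac12p'y,\qquad U=h-(k-p)^2,
\end{equation}
whose compatibility condition is the Kaup--Boussinesq system
\begin{equation}\label{kb}
p_t=2pp'+\tfrac12h',\qquad h_t=2(ph)'-\tfrac12p'''.
\end{equation}
For $m=1$ the substitution $v=-2p(\frac x2,\frac t2)$, $1+\eta=h(\frac x2,\frac t2)$ gives the water wave model
$$
\eta_t+v_x+(\eta v)_x-v_{xxx}=0,\qquad v_t+\eta_x+vv_x=0,
$$
also called the good Kaup--Broer--Kupershmidt system.

Korotyaev, Mantile and Mokeev \cite{KMM} solved the inverse scattering and resonance problems for \eqref{eq} on the half-line, for $m=0$ and compactly supported Miura potentials $q=u'+u^2$. This hypothesis excludes eigenvalues, as do most existence theorems in the subject. When eigenvalues are present, the inverse problem can fail to have a smooth solution. We work on the line, determine exactly how this failure occurs, and deduce a description of all Schwartz solutions of \eqref{kb} for all times.

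\subsection{The potential class $\cP$: Inverse scattering with eigenvalues}

Let $\cP$ be the set of real pairs $(p,h)$ with $p,\,h-m^2\in\mS$. Put
$$
\Omega=\C\setminus\{k\in\R:|k|\ge m\},\qquad \ka=\sqrt{m^2-k^2},\qquad \Re\ka>0\ \text{ in }\Omega .
$$
Let $\Gamma$ consist of the two sides of the cut $\{k\in\R:|k|>m\}$; they are distinguished in $\ol\Omega$. The Jost solutions of \eqref{eq} satisfy $f_\pm\sim e^{\mp\ka x}$ as $x\to\pm\infty$. With $W(f,g)=fg'-f'g$ we set
$$
a=\frac{W(f_+,f_-)}{2\ka},\qquad \vp=\frac{f_-}{a}.
$$
The \emph{eigenvalues} are the zeros of $a$ in $\Omega$. Let $\cF$ be the set of real rational functions that vanish at infinity and have all their poles in $\Omega$. The \emph{scattering data} $(R,\Pi)$, $\Pi\in\cF$, are defined by
\begin{equation}\label{data}
\vp=\ol{f_+}+Rf_+\ \text{ on }\Gamma,\qquad \vp-\Pi f_+\ \text{ is holomorphic in }\Omega .
\end{equation}
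The poles of $\Pi$ are the eigenvalues, and its principal parts are the norming constants. Let $R_t=e^{-2\ka kt}R$, and let $\Pi_t$ be the sum of the principal parts of $e^{-2\ka kt}\Pi$.

Given $\Pi\in\cF$, let $Q$ be its monic denominator. If the degree is odd, then $m>0$, and we multiply $Q$ by $k-k_0$, where $k_0\in(-m,m)$ is a fixed point that is not a pole. Thus $\deg Q=2N$. Let $\cA=\R[k]/(Q)$. A function holomorphic near the roots of $Q$ with $f(\bar k)=\ol{f(k)}$ defines an element of $\cA$. In Section \ref{add} we find real polynomials $A_\circ,B_\circ$ such that
\begin{equation}\label{gamma}
\gamma=A_\circ-\ka B_\circ,\quad \gamma^*=A_\circ+\ka B_\circ\quad\text{satisfy}\quad \gamma\gamma^*=Q,\quad \gamma^*\ne0\ \text{ in }\Omega .
\end{equation}
Then $\cB=\gamma/\gamma^*$ is a Blaschke product with the zeros of $Q$.

\begin{definition}
A pair $(R,\Pi)$ with $\Pi\in\cF$ is admissible if $(\cB R,0)$ are the scattering data of some $(p^0,h^0)\in\cP$.
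\end{definition}

The pair $(p^0,h^0)$ is unique and generates a global smooth solution of \eqref{kb}, see Lemmas \ref{uniq} and \ref{global}. With the functions $f_+^0,\vp^0$ of this solution we define
\begin{equation}\label{seed}
y=e^{\ka kt}\vp^0-c\,e^{-\ka kt}f_+^0\in\cA,\qquad c=\cB\Pi\in\cA,
\end{equation}
and, in any real basis of $\cA$,
$$
\Delta(x,t)=\det(y,ky,\dots,k^{N-1}y,w,kw,\dots,k^{N-1}w),\qquad w=y'-i(k-p^0)y .
$$
If $N=0$, then $\Delta=1$. Finally, put
\begin{equation}\label{rec}
p=p^0-\Im(\Delta'/\Delta),\qquad h=h^0-(\log|\Delta|)''.
\end{equation}

\begin{theorem}\label{T1}
\begin{enumerate}
\item The mapping $(p,h)\mapsto(R,\Pi)$ is a bijection from $\cP$ onto the set of admissible data for which $\Delta(\cdot,0)$ has no zeros. Its inverse is given by \eqref{rec}.
\item For all admissible data, $\Delta$ has only finitely many zeros in each strip $\R\times[-T,T]$. Whenever $\Delta(\cdot,t)$ has no zeros, \eqref{rec} is the pair in $\cP$ with the data $(R_t,\Pi_t)$.
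\end{enumerate}
\end{theorem}

\begin{remark}
The eigenvalues, their multiplicities and the norming constants are thus free parameters, except that a discrete set of times must be removed from each orbit $t\mapsto(R_t,\Pi_t)$. Theorem \ref{T3} describes the potentials at those times.
\end{remark}

\subsection{The Kaup--Boussinesq system: Singularities and long-time behaviour}

\begin{definition}
A generalized solution of \eqref{kb} is a pair
$$
p=-\Im(\tau'/\tau),\qquad h=m^2-(\log|\tau|)'',\qquad \tau\in C^\infty(\R^2,\C),
$$
with the following properties:
\begin{enumerate}
\item the singular set $Z=\{\tau=0\}$ is finite in each strip $\R\times[-T,T]$;
\item \eqref{kb} holds in $\R^2\setminus Z$;
\item $p$, $h-m^2$ and all their $x$-derivatives decrease faster than any power as $|x|\to\infty$, locally uniformly in $t$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T2}
For every pair in $\cP$ there is a unique generalized solution that has no singular point at $t=0$ and takes this initial value. It is given by \eqref{rec}. At each non-singular time its scattering data are $(R_t,\Pi_t)$.
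\end{theorem}

The classical solution is the restriction to the interval around $t=0$ that is free of singular times. Hence the next theorem covers every blow-up of a Schwartz solution. Define polynomials $e_n(x,t)$ and $\tau_l(x,t)$ by
$$
e^{2i(\zeta x+\zeta^2t)}=\sum_{n\ge0}e_n\zeta^n,\qquad \tau_l=\det(e_{l+1+r-j})_{r,j=0}^{l-1},\qquad l\ge1,
$$
and put $p_l=-\Im(\tau_l'/\tau_l)$, $h_l=-(\log|\tau_l|)''$. Up to a constant, $\tau_l$ is the Wronskian of the rescaled Hermite polynomials $e_{l+1},\dots,e_{2l}$. We show that it vanishes only at the origin. For example,
$$
\tau_1=-2(x^2-it),\qquad p_1=-\frac{2xt}{x^4+t^2},\qquad h_1=\frac{2x^2(x^4-3t^2)}{(x^4+t^2)^2}.
$$

\begin{theorem}\label{T3}
Let $(p,h)$ be given by \eqref{rec} for some admissible data.
\begin{enumerate}
\item Each singular point $(x_0,t_0)$ has an index $l\in\{1,\dots,N\}$ such that, for all $j\ge0$ and $\rho=|x|+|t|^{1/2}\to0$,
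\begin{equation}\label{prof}
\begin{aligned}
\pa_x^j\big(p(x_0+x,t_0+t)-p_l(x,t)\big)&=O(\rho^{-j}),\\
\pa_x^j\big(h(x_0+x,t_0+t)-h_l(x,t)\big)&=O(\rho^{-j-1}).
\end{aligned}
\end{equation}
In particular, $|t-t_0|^{1/2}\|p(\cdot,t)\|_\infty$ has a finite positive limit as $t\to t_0$.
\item The functions $p(x,t_0)$ and $q(x,t_0)-\dfrac{l(l+1)}{(x-x_0)^2}$ extend smoothly to $x=x_0$.
\item Every index $l\ge1$ occurs. If $(p^0,h^0)$ and the denominator of $\Pi$ are fixed, then for almost every numerator all singular points have index $1$.
\end{enumerate}
\end{theorem}

Now let $m>0$. The velocity attached to an eigenvalue $k_j$ and the group velocity of the radiation are
$$
\nu_j=-\frac{\Re(k_j\ka(k_j))}{\Re\ka(k_j)},\qquad \nu(s)=\frac{m^2}s-2s,\quad s\in\Gamma .
$$
Let $\delta_j^\pm$ be the outer function in $\Omega$, positive on $(-m,m)$, whose modulus at $s\in\Gamma$ is $(1-|R(s)|^2)^{-1/2}$ if $\pm(\nu(s)-\nu_j)>0$, and $1$ otherwise. Let $\Pi^\pm\in\cF$ have at each $k_j$ the principal part of $(\delta_j^\pm)^2\Pi$. The \emph{multi-soliton} $(p^\pm,h^\pm)$ is the solution \eqref{rec} with the data $(0,\Pi^\pm)$. It is elementary, since its background is $(p^0,h^0)=(0,m^2)$.

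\begin{theorem}\label{T4}
Let $m>0$ and let $(p,h)$ be the generalized solution with any initial value in $\cP$. For $\ve>0$ let $\cU^\pm_\ve$ be the set of points of $\R^2$ in whose $\ve$-neighbourhood $|p^\pm|\le1/\ve$. Then
$$
p-p^\pm\to0,\qquad h-h^\pm\to0\qquad\text{as }t\to\pm\infty,
$$
with all derivatives, uniformly on $\cU_\ve^\pm$. If all eigenvalues are real, then $Z$ is finite and the convergence is uniform in $x\in\R$.
\end{theorem}

\begin{remark}
Nothing is assumed about the size of the data, the multiplicities or the thresholds $k=\pm m$. No rate of convergence is claimed. For simple real eigenvalues the multi-soliton splits into solitary waves with velocities $-k_j$. The sets $\cU_\ve^\pm$ appear because a pair of non-real eigenvalues gives a breather that blows up periodically: for $N=1$ and $y=2\sinh\ka(x+kt)$ the singular set is $\{\ka(k_1)(x+k_1t)\in\pi i\mathbb Z\}$.
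\end{remark}

\subsection{A short review}

Inverse scattering for \eqref{eq} without bound states goes back to Jaulent and Jean \cite{JJ72,JJ76}. It was extended by Kamimura \cite{Kam} and, for Miura potentials on the half-line, by Hryniv and Manko \cite{HM}; the paper \cite{KMM} builds on the latter work. Sattinger and Szmigielski \cite{SS} recast the problem as a Riemann--Hilbert problem, proved a vanishing lemma, and obtained global solutions of \eqref{kb} for restricted data. The closest predecessor of Theorem \ref{T1} is the work of Laptev, Shterenberg and Sukhanov \cite{LSS}, who showed for $m=0$ that discrete spectrum generically does not make the soliton solutions singular.

The integrability of \eqref{kb} was found by Kaup \cite{Kaup} and by Jaulent and Miodek \cite{JM}. Angulo \cite{An} proved local well-posedness, orbital stability of solitary waves, and global existence near them. Asymptotic stability is studied in \cite{AS}. That paper refers to a preprint on instability and blow-up for the algebraic soliton, which we have not seen. Klein and Saut \cite{KS} gave numerical evidence for soliton resolution and pointed out that a rigorous solution of the Cauchy problem by inverse scattering was lacking. Theorems \ref{T2}--\ref{T4} supply both for Schwartz data. Rational solutions were constructed by Sachs \cite{Sa}, and in terms of generalized Hermite polynomials by Clarkson \cite{Cl}. What is new here is that the sequence $(p_l,h_l)$ accounts for all singularities.

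Several of our tools are classical. Bound states are removed and restored as in Deift and Trubowitz \cite{DT}, by polynomial Darboux matrices as in \cite{NM}. The trace formulas follow the $\xi$-function method of Gesztesy and Simon \cite{GS}. Lemma \ref{decay} is a compactness version of the steepest descent method \cite{DZ}. Lemma \ref{scale} is modelled on the theorem of Segal and Wilson \cite{SW} that a tau function begins with a Schur polynomial. In our setting reality selects the polynomials $\tau_l$ and forces the zeros to be isolated.

The plan is as follows. Section \ref{jost} treats the Jost solutions and Section \ref{free} the potentials without eigenvalues. Sections \ref{darb} and \ref{zeros} deal with Darboux transformations and their singularities. In Section \ref{add} we add and remove eigenvalues. The main theorems are proved in Section \ref{proof}.

\section{Jost solutions}\label{jost}

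Put $n_\pm=e^{\pm\ka x}f_\pm$, $V=q+2kp$ and $G=f_+\vp=n_+n_-/a$.

\begin{lemma}\label{basic}
Let $(p,h)\in\cP$.
\begin{enumerate}
\item The functions $n_\pm,n_\pm'$ are holomorphic in $\Omega$, continuous in $\ol\Omega$ and smooth on $\Gamma$, and $n_\pm(\bar k)=\ol{n_\pm(k)}$. Locally uniformly in $k\in\Omega$ we have $n_\pm'\in\mS$ and $n_\pm\to a$ as $x\to\mp\infty$.
\item As $k\to\infty$ in either closed half-plane, $n_\pm$ have asymptotic expansions in $k^{-j}$, $j\ge0$, uniform and differentiable in $x$. Moreover, $|a|\to1$ and $G\to1$.
\item On $\Gamma$ we have, with $R_+=R$,
\begin{equation}\label{sc}
n_\mp/a=\ol{n_\pm}+R_\pm e^{\mp2\ka x}n_\pm,\qquad |R_\pm|^2=1-|a|^{-2},
\end{equation}
and $R=O(|k|^{-j})$ for every $j$.
\item There are finitely many eigenvalues, and $1/a$ is continuous at all other points of $\ol\Omega$. There is a unique $\Pi\in\cF$ satisfying \eqref{data}. Its poles are the eigenvalues, with the same multiplicities.
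\end{enumerate}
\end{lemma}

\begin{proof}
We treat $n_+$; the case of $n_-$ is symmetric. We have $n_+''-2\ka n_+'=Vn_+$ and
\begin{equation}\label{volt}
n_+=1+\int_x^\infty\frac{1-e^{-2\ka(s-x)}}{2\ka}Vn_+\,ds,\qquad n_+'=-\int_x^\infty e^{-2\ka(s-x)}Vn_+\,ds .
\end{equation}
The usual iteration, as in \cite{DT}, shows that $n_+,n_+'$ are smooth in $(\ka,k)$ for $\Re\ka\ge0$ and holomorphic for $\Re\ka>0$. Together with the identity $a=n_+n_-+W(n_+,n_-)/(2\ka)$ this gives (i).

In $\ol\C_+$ we have $\ka=-ik(1-m^2k^{-2})^{1/2}$ for large $k$. There is a formal solution $\sum b_j(x)k^{-j}$ with $b_0=\exp(i\int_x^\infty p)$, $b_j(+\infty)=0$ for $j\ge1$, and $b_j'\in\mS$. Its truncation at order $J$ satisfies the first equation in \eqref{volt} up to $O(|k|^{-J-1})$. The kernel is bounded by $C(|q(s)|+|p(s)|)$, so the truncation differs from $n_+$ by $O(|k|^{-J-1})$. Each $x$-derivative costs at most one power of $k$, and $J$ is arbitrary. This proves (ii); the first step of the expansion appears in \cite[Section 2]{KMM}.

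On $\Gamma$ the equation is real and $W(f_+,\ol{f_+})=W(\ol{f_-},f_-)=2\ka$, which gives \eqref{sc}. Differentiating \eqref{sc} we get $2|\ka R|=\lim_{x\to+\infty}|n_-'/a|$. This is $O(|k|^{-j})$, since all coefficients in the expansion of $n_-'$ vanish at infinity.

Near a threshold $\ka$ is a local coordinate, and $2\ka a=W_0+W_1\ka+o(\ka)$. If $W_0=0$, then $|W_1|\ge2$, because $|a|\ge1$ on $\Gamma$. In both cases $1/a$ is continuous at the threshold. So the zeros of $a$ accumulate neither at the boundary nor at infinity. Let $k_j$ be a zero and choose $x_0$ with $f_\pm(x_0,k_j)\ne0$. Put $\varrho=\vp(x_0)/f_+(x_0)$. The solution $\vp-\varrho f_+$ has Cauchy data $(0,2\ka/f_+(x_0))$ at $x_0$, so it is holomorphic at $k_j$. Hence $\Pi$ is the sum of the principal parts of these functions $\varrho$.
\end{proof}

\begin{lemma}\label{uniq}
A pair in $\cP$ is determined by its scattering data.
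\end{lemma}

\begin{proof}
For two pairs with the same data and fixed $x$, the function $E=f_+\wt\vp-\wt f_+\vp$ is holomorphic and bounded in $\Omega$. On $\Gamma$ it equals $-2i\Im(\ol{f_+}\wt f_+)$. Hence $\Re E=0$ and $E$ is locally constant. The Jost solutions are real at $k=m$, so $E=0$. Differentiating $f_+/\vp=\wt f_+/\wt\vp$ in $x$ gives $\vp^2=\wt\vp^2$, and therefore $U=\wt U$.
\end{proof}

We write $\Theta=\ka(x+kt)$, and $\|\cdot\|$ for the norm in $L^2(\R)$.

\begin{lemma}\label{local}
Each pair in $\cP$ generates a unique smooth $\cP$-valued solution of \eqref{kb} on a maximal interval. This interval is $\R$ if $p'$ and $h$ stay bounded. The functions
$$
\psi_+=e^{-\ka kt}f_+=e^{-\Theta}n_+,\qquad \psi_-=e^{\ka kt}\vp=e^{\Theta}n_-/a
$$
solve \eqref{lax}. The function $a$ does not depend on $t$, and \eqref{sc} holds at time $t$ with the initial $R_\pm$ and with $\Theta$ in place of $\ka x$.
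\end{lemma}

\begin{proof}
The local theory is the standard energy method, cf.\ \cite{An}; we record the estimates. The function $z=h-m^2+ip'$ satisfies
$$
z_t=\tfrac i2z''+2(pz)'+2m^2p',\qquad p_t=(p^2)'+\tfrac12\Re z'.
$$
Since $p$ is real and $p'=\Im z$, integration by parts and the Gagliardo--Nirenberg inequality give $|\frac d{dt}\cN_n|\le C_n(1+\|z\|_\infty)\cN_n$ for $\cN_n=\|p\|^2+\|z\|_{H^n}^2$. For two solutions the differences $\dot p=p-\hat p$, $\dot z=z-\hat z$ satisfy
\begin{equation}\label{diff}
\Big|\frac d{dt}\|\dot z\|^2\Big|\le C\lambda\|\dot z\|^2+C\|\hat z'\|_\infty\|\dot p\|\|\dot z\|,\qquad
\Big|\frac d{dt}\|\dot p\|^2\Big|\le \lambda\|\dot p\|^2+\|\dot z\|^2,
\end{equation}
where $\lambda=1+\|z\|_\infty+\|\hat z\|_\infty$. Parabolic regularization now gives existence, uniqueness and the continuation criterion in $H^\infty$. If the energy estimate is repeated with a truncated weight $\langle x\rangle^j$, the commutator involves one more derivative but only the weight $\langle x\rangle^{j-1}$. Induction on $j$ shows that the solution stays in $\mS$.

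By \eqref{kb}, the function $\pa_t\psi_+-(k+p)\psi_+'+\frac12p'\psi_+$ solves $y''=Uy$. It is $o(e^{-\ka x})$ as $x\to+\infty$, so it vanishes. The same argument applies to $e^\Theta n_-$. The remaining claims follow because Wronskians of solutions of \eqref{lax} are constant.
\end{proof}

\section{Potentials without eigenvalues}\label{free}

\begin{lemma}\label{global}
If a pair in $\cP$ has no eigenvalues, then the solution of \eqref{kb} exists for all $t\in\R$.
\end{lemma}

\begin{proof}
For fixed $(x,t)$ the function $G$ is bounded and holomorphic in $\Omega$, and on $\Gamma$
\begin{equation}\label{Gb}
G=|n_\pm|^2+R_\pm e^{\mp2\Theta}n_\pm^2 .
\end{equation}
Hence $\Re G>0$ in $\Omega$. Since $G>0$ on $(-m,m)$ and $G\to1$ at infinity,
\begin{equation}\label{xi}
\log G(k)=\frac1\pi\int_{|s|>m}\frac{\xi(s)\,ds}{s-k},\qquad \xi=\arg G(\cdot+i0),\qquad |\xi|\le\arcsin|R| .
\end{equation}
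The last bound decreases rapidly and does not depend on $(x,t)$. The coefficients of the expansion $G\sim1+\sum_{j\ge1}G_jk^{-j}$ are polynomials without constant term in the moments of $\xi$.

Insert this expansion into the identity $2GG''-G'^2=4UG^2-4\ka^2$. The first two orders give $G_1=p$ and $2G_2=2p^2+h-m^2$. The order $k^{-j}$ expresses $G_j''$ as a polynomial without constant term in $G_1,\dots,G_{j+2}$ and in $G_r',G_r''$ with $r<j$. We use Landau's inequality $\|G_j'\|_\infty^2\le2\|G_j\|_\infty\|G_j''\|_\infty$ and induction on $j$, and then differentiate these relations. This gives:

\smallskip
\noindent$(*)$ If each moment of $\xi$ is bounded, or tends to $0$, uniformly in $x$, then so do $p$, $h-m^2$ and each of their derivatives.
\smallskip

\noindent The moments are bounded by \eqref{xi}, so Lemma \ref{local} applies.
\end{proof}

\begin{lemma}\label{decay}
Let $m>0$ and suppose that there are no eigenvalues. Then $p$, $h-m^2$ and all their derivatives tend to $0$ uniformly in $x$ as $|t|\to\infty$. Suppose that $|t_n|\to\infty$ and $(x_n,t_n)/(|x_n|+|t_n|)\to(x_*,t_*)$. Then at the points $(x_n,t_n)$
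\begin{equation}\label{lim}
n_+\to\delta,\qquad n_-/a\to1/\delta,\qquad n_\pm'\to0
\end{equation}
locally uniformly in $\Omega$. Here $\delta$ is the outer function, positive on $(-m,m)$, with $|\delta(s)|=|a(s)|$ where $x_*<\nu(s)t_*$ and $|\delta(s)|=1$ on the rest of $\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{Gb} and \eqref{sc},
\begin{equation}\label{nb}
|n_\pm|^2\le2|a|^2|G|
\end{equation}
on $\Gamma$. The maximum principle for $n_\pm^2/(a^2(G+\ve))$, $\ve\downarrow0$, extends this bound to $\Omega$. By \eqref{xi}, $\log G$ is locally bounded in $\Omega$, uniformly in $(x,t)$. Since $\Re G>0$, also $|G|\le C/|\Im k|$ for bounded $k$. Thus $|n_\pm|\le C|\Im k|^{-1/2}$ near compact parts of $\Gamma$. Along a subsequence, $n_\pm\to n_\pm^\infty$ and $G\to G^\infty$ locally uniformly, and $\xi\to\xi^\infty$ weak-$*$ in $L^\infty$.

On the upper side of the cut we have $\ka=-i\omega$ with $\omega/s>0$, and
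$$
\pa_s\big(\omega(x+st)\big)=\frac s\omega\,(x-\nu(s)t).
$$
Suppose $x_*>\nu(s_0)t_*$, where $|s_0|>m$. Then in the upper half of a small disc around $s_0$ we have $|e^{-2\Theta}|\le e^{-C|t_n|\Im k}$ with $C>0$. Let $H=n_-/a$ in the upper half of this disc and $H=n_+$ in the lower half. By \eqref{sc} the jump of $H$ is $Re^{-2\Theta}n_+$. For a test function $\chi$ on the disc, Stokes' formula gives
$$
2i\int H\,\bar\pa\chi\,dA=\int_\R\chi Re^{-2\Theta}n_+\,ds=2i\int_{\C_+}e^{-2\Theta}n_+\,\bar\pa\big(\chi R(\Re k)\big)\,dA .
$$
By dominated convergence the right side tends to $0$, and we may pass to the limit on the left. So the limit of $H$ is holomorphic in the disc. That is, $n_-^\infty/a=\ol{n_+^\infty}$ and $G^\infty=|n_+^\infty|^2$ on $\Gamma$ near $s_0$. If $x_*<\nu(s_0)t_*$, the other relation in \eqref{sc} gives $G^\infty=|n_-^\infty|^2$ in the same way.

Hence $\arg G^\infty=0$ almost everywhere on $\Gamma$. By \eqref{xi} this means $\xi^\infty=0$ and $G^\infty=1$. Every sequence with $|t_n|\to\infty$ has such a subsequence. Therefore the moments of $\xi$ tend to $0$ uniformly in $x$, and $(*)$ gives the first claim. Then $n_\pm'\to0$ by \eqref{volt} and \eqref{nb}.

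Since $n_+^\infty n_-^\infty=a$, the function $n_+^\infty$ has the boundary modulus of $\delta$. By \eqref{nb}, $\frac12\le|n_+^\infty|^2\le2|a|^2\le C(1+|\ka|^{-2})$, so it is outer. It is positive on $(-m,m)$, because there $n_+$ is real, has no zeros, and tends to $1$ as $x\to+\infty$. Thus $n_+^\infty=\delta$.
\end{proof}

\section{Darboux transformations}\label{darb}

In this section and the next, $(p,h)$ is any smooth real solution of \eqref{kb} on a strip $\R\times I$. A \emph{seed} consists of a real $2N\times2N$ matrix $K$ and an $\R^{2N}$-valued solution $y$ of \eqref{lax} with $k=K$, such that
$$
\Lambda:\R[k]^2\to\R^{2N},\qquad \Lambda(A,B)=A(K)y+B(K)y',
$$
is onto at one point, and hence at every point. Put $M=\ker\Lambda$, $Q=\det(k-K)$ and
$$
\Delta=\det(y,\dots,K^{N-1}y,w,\dots,K^{N-1}w),\qquad w=y'-i(K-p)y .
$$

Let $\cV_n$ be the space of real pairs $(A,B)$ with $\deg A\le n$ and $\deg B\le n-1$. The leading coefficient $\lc_n(A,B)=A_n+iB_{n-1}$ identifies $\cV_n/\cV_{n-1}$ with $\C$, or with $\R$ if $n=0$. The real spaces $L_n=\lc_n(M\cap\cV_n)$ increase with $n$. Let $d_j$ be the first $n$ with $\dim L_n\ge j$. Counting the codimension of $M$ gives $d_1+d_2-1=2N$. Therefore
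\begin{equation}\label{index}
d_1=N-l,\qquad d_2=N+l+1,\qquad 0\le l\le N .
\end{equation}
We call $l$ the \emph{index} of the seed at the given point.

Column operations in $\Delta$ replace $K^jw$ by $K^jy'$ for $j<N-1$, and $K^{N-1}w$ by $K^{N-1}y'-iK^Ny$. So, up to a fixed sign, $\Delta$ is the determinant of $\Lambda|_{\cV_N}$ bordered by the row $\lc_N$. In other words, the signed maximal minors of $\Lambda|_{\cV_N}$ form an element of $M\cap\cV_N$ with leading coefficient $\Delta$. Since $\dim(M\cap\cV_N)=l+1$, we obtain
\begin{equation}\label{reg}
\Delta\ne0\iff l=0\iff M\cap\cV_{N-1}=0 .
\end{equation}
Where $\Delta\ne0$, let $g=(A,B)$ be the element of $M\cap\cV_N$ with $\lc_Ng=\Delta/|\Delta|$, and put $D\psi=A\psi+B\psi'$.

\begin{lemma}\label{darboux}
On the set $\{\Delta\ne0\}$ the pair
$$
\wt p=p-\Im(\Delta'/\Delta),\qquad \wt h=h-(\log|\Delta|)''
$$
solves \eqref{kb}. The operator $D$ maps solutions of \eqref{lax} for $(p,h)$ to solutions for $(\wt p,\wt h)$, and it multiplies Wronskians by $Q(k)$.
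\end{lemma}

\begin{proof}
For a pair $e=(A,B)$ depending on $(x,t)$, define $\nabla_xe$ and $\nabla_te$ by differentiating $A\psi+B\psi'$ with the help of \eqref{lax}:
$$
\begin{aligned}
\nabla_xe&=(A'+UB,\ A+B'),\\
\nabla_te&=(k+p)(UB,A)+\big(A_t-\tfrac12p'A-\tfrac12p''B,\ B_t+\tfrac12p'B\big).
\end{aligned}
$$
These operators commute, preserve sections of $M$, and obey the Leibniz rule for $\det(e_1,e_2)$. They map $\cV_n$ to $\cV_{n+1}$ and $\cV_{n+2}$ respectively, and multiply the leading coefficient by $i$.

The leading coefficients of $g$ and $\nabla_xg$ are independent over $\R$, and $M\cap\cV_N=\R g$. Lowering degrees shows that $g,\nabla_xg$ is a basis of the $\R[k]$-module $M$. Its determinant is monic, so it is the characteristic polynomial of $k$ on $\R[k]^2/M$:
\begin{equation}\label{detQ}
\det(g,\nabla_xg)=A(A+B')-B(A'+UB)=Q .
\end{equation}
Expand $\nabla_x^2g$ and $\nabla_tg$ in this basis. Using $Q_x=Q_t=0$ and comparing leading coefficients, we get
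$$
\nabla_x^2g=\wt Ug,\qquad \nabla_tg=(k+\alpha)\nabla_xg-\tfrac12\alpha'g,\qquad \wt U=\wt h-(k-\wt p)^2
$$
with some real functions $\wt p,\wt h,\alpha$. It remains to identify them.

The equation $\sigma'+\sigma^2=U$ has a unique formal solution in powers of $1/k$ with leading term $ik$, namely
$$
\sigma=i(k-p)+\frac r{2ik}+O(k^{-2}),\qquad r=h+ip'.
$$
Write $[e]=A+B\sigma$, so that $[\nabla_xe]=[e]'+\sigma[e]$. Then $\wt\sigma=\sigma+[g]'/[g]$ is the corresponding series for $\wt U$. Define $\beta$ by $[g]=k^N\frac\Delta{|\Delta|}(1+\beta/k+\dots)$. We obtain
$$
\wt p=p-\Im(\Delta'/\Delta),\qquad \wt r=r+2i\beta'.
$$
Further, $[\nabla_tg]/[g]=(k+p)\sigma+O(1)=ik^2+O(1)$. This also equals $(k+\alpha)\wt\sigma+O(1)$, so $\alpha=\wt p$.

The vectors $\hat y=e^{ixK}y$ and $\hat w=e^{ixK}w$ satisfy
$$
\hat y'=i(2K-p)\hat y+\hat w,\qquad \hat w'=r\hat y+ip\hat w .
$$
The relation $g\in M$ reads $(A+i(k-p)B)(K)y+B(K)w=0$. Hence $K^Ny$ equals $-\beta K^{N-1}y$ plus a combination of the other columns of $\Delta$. Differentiating $\det(e^{ixK})\Delta$ column by column gives $\Delta'/\Delta+i\operatorname{tr}K=-2i\beta$. So $\wt r=r-(\Delta'/\Delta)'$, whose real part is the formula for $\wt h$.

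The claim on Wronskians is \eqref{detQ}. The new Lax pair thus has two independent solutions whenever $Q(k)\ne0$, so $(\wt p,\wt h)$ solves \eqref{kb}.
\end{proof}

\section{Zeros of the determinant}\label{zeros}

\begin{lemma}\label{scale}
Let a seed have index $l\ge1$ at $(0,0)$. Then
$$
\Delta_\ve(X,T)=\ve^{-l(l+1)}\Delta(\ve X,\ve^2T)
$$
extends smoothly in $(\ve,X,T)$ to $\ve=0$, and $\Delta_0$ is a nonzero constant multiple of $\tau_l$. The only real zero of $\tau_l$ is the origin.
\end{lemma}

\begin{proof}
At the origin put $F_n=\Lambda\cV_n$ and choose complements $F_n=F_{n-1}\oplus E_n$. Then $E_n\cong\C/L_n$ for $n\ge1$, and $E_0\cong\R/L_0$. Let $S_\ve$ act on $E_n$ as $\ve^{-n}$, and set
$$
K_\ve=\ve S_\ve KS_\ve^{-1},\qquad y_\ve(X,T)=S_\ve y(\ve X,\ve^2T).
$$
This is a seed over the solution $(\ve p,\ve^2h)(\ve X,\ve^2T)$. By \eqref{index},
$$
\sum_n n\dim E_n=\binom{d_1}2+\binom{d_2}2=N^2+l(l+1).
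$$
So its determinant is $\ve^{N^2}\det S_\ve\cdot\Delta(\ve X,\ve^2T)=\Delta_\ve$. At the origin we have $KF_n\subset F_{n+1}$, $y\in F_0$ and $y'\in F_1$. Hence $K_\ve$ and the Cauchy data of $y_\ve$ are polynomials in $\ve$. Smooth dependence of solutions of linear differential equations on parameters gives the smooth extension.

We now describe the limit. Identify $\bigoplus E_n$ with the space of power series $\sum u_n\zeta^n$ with $u_0\in\R$ and $u_n\in\C$, modulo those with $u_n\in L_n$ for all $n$. Then $K_0$ is multiplication by $\zeta$, the Cauchy data are $1$ and $i\zeta$, and the background is $(0,0)$. This is again a seed, and
$$
y_0=e^{i\theta},\qquad \Lambda(A,B)=(A+i\zeta B)e^{i\theta},\qquad \theta=\zeta X+\zeta^2T .
$$

Let $L_n=e^{i\vartheta}\R$ for $d_1\le n<d_2$. In the bordered determinant, the coefficients of degree less than $d_1$ form a unipotent diagonal block of a block triangular matrix. In the remaining block we write $A+i\zeta B=e^{i\vartheta}\zeta^{d_1}H$ with $\deg H\le l$. Its rows are the coefficient $H_l$ and the coefficients of degrees $0,\dots,2l$ of $\Im(He^{i\theta})$, where $\zeta$ is treated as real. If $d_1=0$, both the unknown $\Im H_0$ and the row $\Im H_0$ are absent, which does not change the determinant.

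Take $H$ and $\ol H$ as independent unknowns, and multiply by $e^{i\theta}$, which is unipotent. The rows become $H_l$ and the first $2l+1$ coefficients of $He^{2i\theta}-\ol H$. The unknowns $\ol H$ eliminate the degrees $0,\dots,l$. What remains is the matrix $(e_{n-j})$ with $l+1\le n\le2l$ and $0\le j\le l-1$. Its determinant is $\tau_l$.

Suppose that $\tau_l(X,T)=0$. By \eqref{reg} there is $H\ne0$ with $\deg H\le l-1$ and $\Im(He^{i\theta})=O(\zeta^{2l+1})$. Then
$$
\Im\big(\ol{He^{i\theta}}\,\pa_\zeta(He^{i\theta})\big)=\Im(\ol H\,\pa_\zeta H)+(X+2\zeta T)|H|^2
$$
is $O(\zeta^{2l})$. The right side is a polynomial of degree at most $2l-1$, so it vanishes. Its first term has lower degree than $|H|^2$. Hence $X=T=0$.
\end{proof}

\begin{corollary}\label{isol}
For every seed the zeros of $\Delta$ are isolated. At a zero of index $l$ the pair $(\wt p,\wt h)$ satisfies \eqref{prof} and part (ii) of Theorem \ref{T3}. Moreover,
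$$
0<\|p_l(\cdot,1)\|_\infty=\|p_l(\cdot,-1)\|_\infty<\infty,
$$
so $\wt p$ is unbounded near each zero.
\end{corollary}

\begin{proof}
For small $\ve$ the function $\Delta_\ve$ has no zeros near the curve $X^4+T^2=1$, and there $\Delta_\ve=\Delta_0+O(\ve)$ with all derivatives. This gives the isolation and \eqref{prof}. Part (ii) follows from $\Delta(x,0)=x^{l(l+1)}\Delta_x(1,0)$.

By Lemma \ref{darboux}, $(p_l,h_l)$ solves \eqref{kb} away from the origin. Since $h_l(x,0)=l(l+1)/x^2$ is not constant, $p_l\not\equiv0$. Finally, $p_l(\ve x,\ve^2t)=\ve^{-1}p_l(x,t)$ and $\tau_l(x,-t)=\ol{\tau_l(x,t)}$.
\end{proof}

\section{Adding and removing eigenvalues}\label{add}

Let $Q$ and $\cA$ be as in the Introduction. We use seeds with values in $\cA$, where $K$ is multiplication by $k$. The algebra $\cA$ is a direct sum of components, one for each real root and one for each conjugate pair of roots. A solution $y$ is a seed if $y$ and $y'$ do not vanish together at a root.

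Let $\mu\in\cA$ satisfy $\mu^2=\ka^2$. If $A+\mu B=0$ in $\cA$, then $Q$ divides $A^2+(k^2-m^2)B^2$. For $(A,B)\in\cV_{N-1}$ this forces $A=B=0$. So the Cauchy data $(1,\mu)$ have index $0$. Let $g_\mu\in\cV_N$ be the corresponding pair, and put $(A_\circ,B_\circ)=g_{-\ka}$. The polynomial $A_\circ^2-\ka^2B_\circ^2$ is monic of degree $2N$, so it equals $Q$. This proves \eqref{gamma}. Note that $g_\ka=\pm(A_\circ,-B_\circ)$, and that $\gamma^*=\ol\gamma$ and $Q>0$ on $\Gamma$.

\begin{lemma}\label{tails}
Let $y$ be a seed over a $\cP$-valued solution. Suppose that $y$ is invertible for large $|x|$ and that $y'/y-\mu_\pm$ decreases rapidly with all derivatives as $x\to\pm\infty$, where $\mu_\pm^2=\ka^2$. Then $\Delta\ne0$ for large $|x|$, and $\wt p$, $\wt h-m^2$ decrease rapidly with all derivatives. Up to sign, $g\to g_{\mu_\pm}$ as $x\to\pm\infty$. If the hypotheses hold locally uniformly in $t$, so do the conclusions.
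\end{lemma}

\begin{proof}
We have $\Delta=\det(y)P(y'/y)$. Here $\det(y)\in\R$ is the determinant of multiplication by $y$, and $P$ is a polynomial on $\cA$ with $P(\mu_\pm)\ne0$. Since $(\log|\det y|)'=\operatorname{tr}(y'/y)$, the function $\Delta'/\Delta$ tends rapidly to real constants. The module $M$ depends only on $y'/y$.
\end{proof}

\begin{lemma}\label{adding}
For admissible data, \eqref{rec} is a generalized solution. At each non-singular time it belongs to $\cP$ and has the data $(R_t,\Pi_t)$.
\end{lemma}

\begin{proof}
The function $y=\psi_-^0-c\psi_+^0$ from \eqref{seed} is a seed, because $W(\psi_+^0,y)=2\ka$. The element $c$ is invertible, except that $c=0$ in the component of $k_0$. By Lemma \ref{basic}(i), Lemma \ref{tails} applies with $\mu_+=\ka$, and with $\mu_-=-\ka$ except that $\mu_-=\ka$ at $k_0$. Together with Corollary \ref{isol} it shows that $\Delta$ has finitely many zeros in each strip. By Lemma \ref{darboux}, \eqref{rec} is a generalized solution with
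$$
\tau=\Delta\exp\Big(-\int_x^\infty(s-x)\big(h^0-m^2+i\pa_sp^0\big)\,ds\Big).
$$

Fix a non-singular time and choose the sign of $D$ so that $g\to(A_\circ,-B_\circ)$ as $x\to+\infty$. Then $f_+=Df_+^0/\gamma^*$. The solution $D\vp^0$ is a multiple of $f_-$, and the Wronskian gives $\vp=D\vp^0/\gamma$. Applying $D$ to the first relation in \eqref{data} we get $\vp=\ol{f_+}+R_tf_+$ on $\Gamma$. Finally,
$$
\vp-e^{-2\ka kt}\Pi f_+=\gamma^{-1}e^{-\ka kt}D(\psi_-^0-\cB\Pi\psi_+^0)
$$
is holomorphic in $\Omega$, since $Dy=0$ in $\cA$.
\end{proof}

\begin{lemma}\label{removing}
The data $(R,\Pi)$ of any $(p,h)\in\cP$ are admissible. The corresponding $\Delta(\cdot,0)$ has no zeros, and \eqref{rec} returns $(p,h)$ at $t=0$.
\end{lemma}

\begin{proof}
Take the seed $\psi_+$ over the local solution of Lemma \ref{local}, and consider it at $t=0$. In the components of the eigenvalues, $f_+$ is an invertible multiple of $f_-$. At $k_0$ we have $a\ne0$. So Lemma \ref{tails} applies, with $\mu_+=-\ka$.

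We claim that the index is $0$ at every $x$. Let $(A,B)\in M\cap\cV_{N-1}$ and put
$$
u=Af_++Bf_+',\qquad H=\frac uQ\,(A\vp+B\vp').
$$
The function $u/Q$ is holomorphic in $\Omega$. Hence so is $\Pi u$, and by \eqref{data} so is $A\vp+B\vp'$. By Lemma \ref{basic}, $H$ is continuous in $\ol\Omega$ and $H=O(|k|^{-2})$. On $\Gamma$ we have $QH=|u|^2+Ru^2$. Thus $\Re H\ge0$ in $\Omega$. A nonnegative harmonic function in $\C_+$ that is $O(|k|^{-2})$ on the imaginary axis vanishes identically. Since $|R|<1$, we get $u=0$ on $\Gamma$. There $f_+'/f_+$ is not real, so $A=B=0$. This proves the claim.

The transformation therefore gives a pair $(p^0,h^0)\in\cP$. Let $g=(A,B)$ and $D$ now refer to this transformation. As in Lemma \ref{adding}, for a suitable sign,
$$
f_+^0=Df_+/\gamma,\qquad \vp^0=D\vp/\gamma^* .
$$
The function $\vp^0$ is holomorphic in $\Omega$, and $\vp^0=\ol{f_+^0}+\cB Rf_+^0$ on $\Gamma$. So the new data are $(\cB R,0)$.

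Let $D^\#$ correspond to $g^\#=(A+B',-B)\in\cV_N$. Its leading coefficient has modulus $1$, and \eqref{detQ} gives $D^\#D\psi=Q\psi$ for all solutions $\psi$. Hence
$$
D^\#(\vp^0-\cB\Pi f_+^0)=\gamma(\vp-\Pi f_+)=0\quad\text{in }\cA .
$$
So $g^\#$ and $\nabla_xg^\#$ belong to the module of the seed \eqref{seed}. For this seed $L_{N+1}=\C$, and its index is $0$ by \eqref{index}. Its Darboux operator is then $\pm D^\#$, which leads back to $(p,h)$.
\end{proof}

\section{Proof of the main theorems}\label{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Combine Lemmas \ref{uniq}, \ref{adding} and \ref{removing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Lemmas \ref{removing} and \ref{adding} give existence and the evolution of the data. Let $(\hat p,\hat h)$, with function $\hat\tau$, be another generalized solution with the same initial value. The two coincide for small $|t|$ by Lemma \ref{local}. Suppose that they coincide for $0\le t<T$. We show that they coincide beyond $T$; negative times are treated in the same way.

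Fix a large $x_1$. For $t$ near $T$, multiply $\hat\tau$ by a smooth factor $e^{\alpha(t)+\beta(t)x}$, with $\beta$ real, so that $\hat\tau=\tau$ and $\Re(\hat\tau'/\hat\tau)=\Re(\tau'/\tau)$ at $x=x_1$. This does not change $(\hat p,\hat h)$. Now $\hat\tau=\tau$ for $t\le T$ near $T$.

Let $\sigma=t-T>0$ be small. On bounded $x$-intervals, $\hat\tau-\tau$ and all its derivatives are $O(\sigma^n)$ for every $n$, while $|\tau|$ is bounded below by a power of $\sigma$ by Lemma \ref{scale}. For large $|x|$, the difference of the two solutions vanishes for $t\le T$, and all its $(x,t)$-derivatives decrease rapidly in $x$. In the notation of \eqref{diff}, we conclude that
$$
\cN=\|\dot z\|^2+\sigma^{-1}\|\dot p\|^2=O(\sigma^n)\quad\text{for every }n .
$$
These bounds and Corollary \ref{isol} also give $\lambda\le C\sigma^{-1}$ and $\|\hat z'\|_\infty\le C\sigma^{-3/2}$. By \eqref{diff}, $\frac d{dt}\cN\le C\cN/\sigma$. So $\sigma^{-C}\cN$ is nonincreasing and tends to $0$ as $\sigma\downarrow0$. Hence $\cN=0$.
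\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Parts (i) and (ii) follow from Corollary \ref{isol}. To obtain a given index $l$, take the background $(0,m^2)$, $N=l$ and $c=1$; that is, let $\Pi$ be the sum of the principal parts of $1/\cB$. Then $y=2\sinh\Theta$ vanishes at the origin. So $(1,0)\in M$ there, and the index is $N$.

Now fix the background and $Q$. Suppose that the index is at least $2$ at some $(x,t)$. Then $M$ contains a nonzero $(A,B)\in\cV_{N-2}$. Write $(A,B)=E\cdot(A_1,B_1)$, where $E=\gcd(A,B,Q)$ has degree $e$. We have
$$
A_1\psi^0_-+B_1(\psi^0_-)'=c\,\big(A_1\psi^0_++B_1(\psi^0_+)'\big)\quad\text{modulo }Q/E .
$$
The last bracket is invertible modulo $Q/E$. Otherwise both sides would vanish at a root of $Q/E$, and so would $A_1$ and $B_1$, because $W(\psi_+^0,\psi_-^0)\ne0$. Hence $c$ modulo $Q/E$ is a smooth function of $(x,t)$ and of the line spanned by $(A_1,B_1)\in\cV_{N-2-e}$. So $c$ lies in a finite union of smooth images of manifolds of dimension
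$$
2+2(N-2-e)+e\le2N-2 .
$$
On the other hand, $c$ is an injective linear function of the numerator of $\Pi$, which has at least $2N-1$ coefficients. The exceptional numerators therefore have measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We treat $t\to+\infty$; the other case is the same. Let $(x_n,t_n)$ be any sequence with $t_n\to+\infty$. Passing to a subsequence, we may apply Lemma \ref{decay} to $(p^0,h^0)$. Note that $|a^0|=(1-|R|^2)^{-1/2}$ on $\Gamma$.

The seed of the multi-soliton is $y^+=e^\Theta-c^+e^{-\Theta}$, where $c^+=c\,(\delta_j^+)^2$ in the component of $k_j$ and $c^+=0$ at $k_0$. By \eqref{lim}, at the points $(x_n,t_n)$,
$$
\delta\binom y{y'}=\left[\begin{pmatrix}1&1\\ \ka&-\ka\end{pmatrix}+o(1)\right]\binom{e^\Theta}{-c\,\delta^2e^{-\Theta}} .
$$
If $x_n/t_n\to\nu_j$, then $\delta=\delta_j^+$, so $c\,\delta^2=c^+$ in the component of $k_j$. The same equality holds at $k_0$. In every other component one of $e^{\pm2\Theta}$ tends to $0$, and $y'/y$ and $(y^+)'/y^+$ have the same limit. In all cases
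$$
\binom y{y'}=b_n\,(I+o(1))\binom{y^+}{(y^+)'}
$$
with invertible $b_n\in\cA$. Regard the modules $M_n,M_n^+$ of the two seeds at $(x_n,t_n)$ as $2N$-dimensional subspaces of $\cA^2$. Along a subsequence they converge to the same submodule $M_\infty$.

Fix a complement of $M_\infty$ and project onto it along $M_n$ or $M_n^+$. This presents both seeds in new real bases, in which their matrices $K$ and their Cauchy data at $(x_n,t_n)$ have a common limit. The limit is the action of $k$ on $\cA^2/M_\infty$ together with the classes of $(1,0)$ and $(0,1)$. It defines a seed over $(0,m^2)$, with determinant $\Delta_\infty$. By Lemma \ref{decay}, the translates of $(p^0,h^0)$ by $(x_n,t_n)$ tend to $(0,m^2)$. So, after multiplication by real constants, the translates of $\Delta$ and of $\Delta^+$ both converge to $\Delta_\infty$ in $C^\infty_{\rm loc}(\R^2)$.

If $\Delta_\infty(0,0)\ne0$, then $(x_n,t_n)\notin Z$ for large $n$, and $p-p^+$, $h-h^+$ tend to $0$ at $(x_n,t_n)$ with all derivatives. It remains to verify this condition in the two cases of the theorem.

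Let $(x_n,t_n)\in\cU_\ve^+$. Then $|\Im(\Delta_\infty'/\Delta_\infty)|\le1/\ve$ near the origin wherever $\Delta_\infty\ne0$. By Corollary \ref{isol}, $\Delta_\infty(0,0)\ne0$.

Now let all eigenvalues be real and let $x_n$ be arbitrary. Take $(A,B)\in M_\infty\cap\cV_{N-1}$ and pairs $(A_n,B_n)\in M_n^+$ converging to it. The functions $u_n=A_n+\ka B_n$ and $u_n^*=A_n-\ka B_n$ satisfy
\begin{equation}\label{uu}
u_n=c^+e^{-2\Theta}u_n^*\quad\text{in }\cA .
\end{equation}
The velocities $\nu_j=-k_j$ are distinct, so $x_n/t_n\to\nu_j$ for at most one $j$. In every other component, \eqref{uu} shows that one of the limits $u,u^*$ is zero. Let the remaining eigenvalue $k_j$, if there is one, have multiplicity $r$. Differentiating \eqref{uu} in $k$ gives
$$
u_n^*\pa_ku_n-u_n\pa_ku_n^*=\Big(\frac{\pa_kc^+}{c^+}-2\pa_k\Theta\Big)u_nu_n^*\quad\text{modulo }(k-k_j)^{r-1}.
$$
Divide by $t_n$. The limit of $\pa_k\Theta/t_n$ is $\pa_k(\ka\cdot(k-k_j))$, which does not vanish at $k_j$. Hence $uu^*$ vanishes at $k_j$ to order at least $r-1$.

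So the polynomial $uu^*=A^2+(k^2-m^2)B^2$, of degree at most $2N-2$, has at least $2N-1$ zeros. Thus $A=B=0$, and $\Delta_\infty(0,0)\ne0$ by \eqref{reg}. This proves the uniform convergence. It also shows that $Z$ lies in a strip and is therefore finite.
\end{proof}

\end{document}
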